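# Square-Root-Logarithmic Bounds for Time-Windows TSP with Predictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chawla and Christou gave a polynomial-time algorithm for online time-windows TSP with predictions with competitive ratio $O(\rho^2\lambda\log\min\{D,L_{\max}\})$. Here $\lambda$ measures the location error and $\rho$ the reward error. Under the same hypotheses we obtain $O(\rho^2(\lambda+\sqrt\lambda\,\log^{1/2+\varepsilon}\min\{D,L_{\max}\}))$ for every fixed $\varepsilon>0$. The first term is necessary for every algorithm. For $\rho=1$, the second is necessary for polynomial-time algorithms up to an arbitrarily small power of the logarithm, unless NP has randomized quasi-polynomial algorithms. In particular, under this assumption the approximability of offline orienteering with time windows is $\log^{1/2\pm\varepsilon}n$.

## 1. Introduction

### Model

We use the model of [3]. The network is a connected undirected graph with vertex set $V$, positive integer edge lengths, distance function $\ell$ and diameter $D$. A request $v$ has a location $x_v$, an integer window $[r_v,d_v]$ and a reward $\pi_v$. The server picks a starting vertex at time $0$ and moves at unit speed. It earns $\pi_v$ by spending one unit of service time at $x_v$ within the window.

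Each of the $n$ true requests is revealed at its release time $r_v$. In advance, the algorithm receives the network, $n$ predicted requests and an integer $\Lambda\ge0$. An unknown bijection matches true requests to predicted ones. Matched requests have locations within distance $\Lambda$, window endpoints within $\tau$, and rewards within a factor $\rho$.

Let $L_{\min}$ and $L_{\max}$ be the least and greatest lengths of a true or predicted window. As in [3], assume
$$\tau\le L_{\min}/2,\qquad \Lambda\le (L_{\min}-1)/4. \tag{1}$$
Put $\lambda=2\Lambda+1$. Logarithms are in base 2.

Each served request takes its own unit of time, even if several share a vertex. This is the convention of the introduction and proofs of [3]. Section 7.1 shows that their theorem needs it too.

### Previous results

The main theorem of Chawla and Christou [3] gives competitive ratio
$$O(\rho^2\lambda\log\min\{D,L_{\max}\})$$
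in polynomial time. They also give separate lower bounds $\Omega(\lambda)$ and $\Omega(\rho^2)$.

Their logarithm can be replaced by any offline approximation ratio. The best published polynomial-time ratios I know are $O(\log^2 n)$ [1], $O(\log L_{\max})$ [4], and, with free endpoints, $O(1+\log(L_{\max}/L_{\min}))$ [4, 9]. Quasi-polynomial time gives a logarithmic ratio [5]. Chekuri and Korula [4] conjectured that $O(\log\mathrm{OPT})$ is achievable in polynomial time for unit rewards. With deadlines only, the known ratios are $O(\log n)$ in polynomial time [1] and $O(1)$ in time quasi-polynomial in $n$ and $D$ [10].

The offline problem was known to be APX-hard [2]. Hardness $\Omega(\log\log n/\log\log\log n)$ was known when a request may have many windows [11]. The conference abstract [6] also concerns the online problem; I have seen only part of it and make no comparison with it.

### New results

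**Theorem 1.** Fix $\varepsilon\in(0,1]$. Under (1), a polynomial-time randomized online algorithm has competitive ratio
$$O\!\Big(\rho^2\big(\lambda+\sqrt{\lambda}\,\log^{1/2+\varepsilon}\kappa\big)\Big),\qquad \kappa=4+\min\Big\{n,\frac{D}{L_{\min}},\frac{L_{\max}}{L_{\min}}\Big\}.$$

For bounded errors, the exponent of the logarithm drops from $1$ to $1/2+\varepsilon$. For $\lambda\ge\log^{1+2\varepsilon}\kappa$, the logarithm disappears.

**Theorem 2.** The following bounds hold on trees satisfying (1), with $\tau=0$.

(a) For all integers $\Lambda\ge0$ and $\rho\ge1$, every online algorithm has ratio $\Omega(\rho^2\lambda)$.

(b) Fix $a\in[0,1)$ and $\varepsilon>0$. Consider instances with $n,D,L_{\max}\le Z$, $\rho=1$ and $\Lambda=\lfloor\log^aZ\rfloor-1$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}})$, no polynomial-time algorithm has ratio at most $\sqrt\lambda\,\log^{1/2-\varepsilon}Z$ for all large $Z$.

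**Corollary 3.** For every fixed $\varepsilon>0$, undirected orienteering with time windows has a deterministic polynomial-time $O(\log^{1/2+\varepsilon}n)$-approximation, even with prescribed endpoints. It has no polynomial-time $\log^{1/2-\varepsilon}n$-approximation, even on trees, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}})$.

For unit rewards, $n$ can be replaced by $\mathrm{OPT}$ in the upper bound. This proves the undirected case of the Chekuri–Korula conjecture.

### Approach and credit

We start from recursive greedy [5], in the multiway dynamic-programming form of Rohwedder and Zenklusen [15], which is based on work of Fischer and Rohwedder. We add two ingredients.

1. We group the $h$ recursion levels, each with branching $b$, into bands of $m$ levels. Each selected request interferes with later choices in one band only. The loss is then the sum $O(\lambda+bm+\lambda h/m)$, and balancing it gives the square root.
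2. We discard small pieces of the optimum and reroute through vertices that are cheap to guess. The guessing costs telescope, like the volume ratios in [7], and the running time becomes polynomial. Rohwedder [14] avoids guessing in a different way, obtaining ratio $2^{O(\sqrt{\log n\log\log n})}$ for submodular orienteering.

The online detours and the random time shift follow [3]. The lower bound uses a coverage gadget in the style of Feige [8] and recursive amplification in the spirit of [11, 12].

## 2. Schedules and fans

Sections 2–5 are offline and allow any integer service time $S\ge0$. Let $N\ge n+4$ bound the input size.

A *state* is a pair $P=(x(P),t(P))\in V\times\mathbb Z$. Write $(x,t)\preceq(x',t')$ if $t+\ell(x,x')\le t'$. This relation is transitive.

A *schedule* is a sequence of distinct requests $v_1,\dots,v_p$ with integer start times $t_i$ such that
$$[t_i,t_i+S]\subseteq[r_{v_i},d_{v_i}],\qquad (x_{v_i},t_i+S)\preceq(x_{v_{i+1}},t_{i+1}).$$
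It lies *between* $P$ and $P'$ if $P\preceq(x_{v_1},t_1)$ and $(x_{v_p},t_p+S)\preceq P'$. The empty schedule lies between any $P\preceq P'$. A schedule is *flat* if each of its windows contains the whole interval $[t_1,t_p+S]$. We write $\pi(A)$ for the total reward of a set or schedule $A$.

A *fan of width $s$* consists of states $P_0\preceq\dots\preceq P_k$ and, for each *step* $i$, of $s$ possibly empty flat schedules between $P_{i-1}$ and $P_i$. No request may occur twice in the fan. Its *value* is the total reward of all its requests, although a server can follow only one schedule per step.

**Proposition 4.** Given states $P\preceq P'$ and integers $s\ge1$ and $4\le\kappa\le N$, a deterministic algorithm finds a schedule between $P$ and $P'$ in time $N^{O(1/\varepsilon)}$. Its reward is at least $1/\beta$ times the value of any width-$s$ fan between $P$ and $P'$ with at most $\kappa$ nonempty steps, where
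$$\beta=\beta(s,\kappa)=O\big(s+\sqrt s\,\log^{1/2+\varepsilon}\kappa\big).$$

The proof occupies Sections 3 and 4. We first record three standard tools.

**Rounding.** Delete requests that cannot be served even alone, and let $\pi_{\max}$ be the largest remaining reward. Round rewards down to multiples of $\pi_{\max}/n$. Any fan loses at most $\pi_{\max}$. Comparing our output with the best single request therefore increases the ratio by at most $1$. So we assume that rewards lie in $\{1,\dots,n\}$.

**Bisection.** Suppose a predicate on the integers of $[t_0,t_1]$ holds throughout $[t^*,t_1]$. Bisection finds a $t$ at which it holds and such that either $t=t_0$ or it fails at $t-1$. Then $t\le t^*$, even if the predicate is not monotone.

**Orienteering.** Given a metric, two endpoints and a length budget, the maximum number of points on a path between the endpoints within the budget can be 3-approximated in polynomial time [1]. Small integer rewards are handled by copying points.

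**Lemma 5.** Let $T$ be a given time bound. A polynomial-time procedure $\mathrm{Direct}(P,y,R)$ returns schedules of requests from $R$, each lying between $P$ and a specified end state at vertex $y$, with this guarantee. If a flat schedule in $R$ of reward $X$ lies between $P$ and $(y,t^*)$, where $t^*\le T$, then some returned schedule has end time at most $t^*$ and reward at least $X/3$.

*Proof.* First fix the end state $(y,t)$. Enumerate the first request $u$, the last request $w$, the largest release time $r$ and the smallest deadline $d$ of the flat schedule. Keep the requests whose windows contain $[r,d]$. Run orienteering from $u$ to $w$, with distance $\ell+S$ between distinct requests and budget
$$\min\{d,\ t-\ell(x_w,y)\}-\max\{r,\ t(P)+\ell(x(P),x_u)\}-S.$$
Every path within this budget gives a valid schedule. For $t\ge t^*$, the given flat schedule is such a path. Now bisect on $t\le T$ for each integer reward target in $[0,n^2]$. ∎

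## 3. A decomposition that is cheap to guess

Set
$$b=\lceil\log^\varepsilon\kappa\rceil\ge2,\qquad h=\lceil\log_b(16\kappa)\rceil .$$
Then $h=O(\log\kappa)$, and also $h=O(\log N/(\varepsilon\log\log N))$. Hence
$$(\log N)^{O(h)}=N^{O(1/\varepsilon)}. \tag{2}$$

For $P\preceq P'$ define the *ellipse*
$$E(P,P')=\{y\in V:\ \ell(x(P),y)+\ell(y,x(P'))\le t(P')-t(P)\}.$$
It consists of the vertices $y$ with $P\preceq(y,t)\preceq P'$ for some $t$. Ellipses are nonempty, they grow when $P$ decreases or $P'$ increases under $\preceq$, and $|E(P,P)|=1$. There are at most $|V|^3$ distinct ellipses.

**Lemma 6.** Let $\Gamma=8(3\ln|V|+1)$. For each unordered pair of vertices, possibly equal, one can compute $O(\log N)$ lists of vertices in polynomial time with this property. For any states $P\preceq P'$ at these vertices, one of the lists meets every ellipse $E\subseteq E(P,P')$ within its first $\Gamma|E(P,P')|/|E|$ entries.

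*Proof.* For each $i\le\lceil\log|V|\rceil$, take the largest ellipse $C$ with these two foci and at most $2^i$ vertices, if there is one. One such $C$ contains $E(P,P')$ and has $|C|\le2|E(P,P')|$.

For each $j=0,\dots,\lceil\log|C|\rceil$, greedily compute a hitting set for the ellipses $E\subseteq C$ with $|E|\ge2^{-j}|C|$. Each greedy step hits at least a $2^{-j}$ fraction of the remaining ellipses, so $2^j(3\ln|V|+1)$ steps suffice. The list for $C$ concatenates these sets in order of $j$. Finally, every ellipse $E\subseteq C$ is hit at some index $j$ with $2^j\le2|C|/|E|$. ∎

**Lemma 7.** There is a computable $Q_0=N^{O(1/\varepsilon)}$ such that every fan in Proposition 4 of positive value admits an ordered tree as follows. The root has level $h$, levels decrease by one from parent to child and are nonnegative, and nodes have at most $b$ children. Each node $J$ has states $a_J\preceq z_J$, and:

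1. The root has states $P,P'$. If $J$ has children $J_1,\dots,J_p$, then
$$a_J\preceq a_{J_1}\preceq z_{J_1}\preceq\dots\preceq a_{J_p}\preceq z_{J_p}\preceq z_J.$$
2. Each leaf holds a different step of the fan, lying between the leaf's two states. These steps carry at least half of the value.
3. Each internal node is assigned one of the lists of Lemma 6 for its two vertices. For each child $J$, the vertices of $a_J,z_J$ occur in that list at positions $u_J,w_J$. The product of $u_Jw_J$ along any root-to-leaf path is at most $Q_0$.

*Proof.* Merge away empty steps, take $P_0=P$ and $P_k=P'$, and normalize the step values $\omega_1,\dots,\omega_k$ to sum to 1. Represent step $i$ by an *atom* of mass $\omega_i$ at
$$y_i=\omega_1+\dots+\omega_{i-1}+\omega_i/2\in(0,1).$$
Consecutive atoms are $(\omega_i+\omega_{i+1})/2$ apart. Therefore
$$\text{an interval of length }l\text{ with at least two atoms has mass at most }2l. \tag{3}$$

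For real $y$, put $P(y)=P_{|\{i:y_i\le y\}|}$. For an interval $M=(y,y']$, put $E(M)=E(P(y),P(y'))$. Step $i$ lies between $P(y)$ and $P(y')$ whenever $y_i\in M$. Define
$$\Phi(l)=\int_{\mathbb R}\log|E((y,y+l])|\,dy.$$
The function $\Phi$ is nondecreasing. The integrand vanishes on intervals without atoms, so $0\le\Phi(l)\le(1+l)\log|V|$.

*Intervals.* Let $\gamma=1/(32(h+1))$ and choose $\xi$ uniformly in $[0,1]$. The root interval is $(\xi-1,\xi+1]$. The first and last $\gamma$ fractions of an interval are its *margins*, and the rest is its *core*. At each positive level, split the core into $b$ equal children.

Level-$j$ intervals have length $l_j=2((1-2\gamma)/b)^{h-j}$ and total length at most 2. The left endpoint of each has probability density at most 1.

Follow each atom downward from the root. If it lies in a margin, discard it. If it lies in the core of an interval with no other atom, stop; that interval is its leaf. If neither has happened by the end of level 0, discard it.

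The margins have total length at most $4\gamma(h+1)=1/8$, so they remove expected mass at most $1/8$. At most $\kappa/2$ level-0 intervals contain two or more atoms. By (3), these remove mass at most $\kappa l_0\le1/8$.

*States.* Assign states from the top down. Give the root the states $P,P'$. Once $J'$ has states, give it the list that Lemma 6 provides for them.

Let $J$ be a child of $J'$ and let $M=(y,y']$ be a margin of $J$. Choose the first list entry in $E(M)$, with a time that places it between $P(y)$ and $P(y')$. The left margin gives $a_J$ and the right margin gives $z_J$.

Since $M$ is in the core of $J'$, we have inductively $E(M)\subseteq E(a_{J'},z_{J'})\subseteq E(J')$. So the entry exists, and its position is at most $\Gamma|E(J')|/|E(M)|$. Property 1 holds by construction, and each leaf's step lies between its states.

*Positions.* For $J=(y,y+l_j]$ with $j<h$, the interval $J^+=(y-l_{j+1},y+l_{j+1}]$ contains the parent of $J$. Define
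$$c(J)=\sum_{M\text{ margin of }J}\log\frac{|E(J^+)|}{|E(M)|}\in[0,\,2\log|V|].$$
Then $u_Jw_J\le\Gamma^2\,2^{c(J)}$. The quantity $c(J)$ is a nonnegative function of $y$, and $y$ has density at most 1. Hence
$$\mathbb E\,c(J)\le2\big(\Phi(2l_{j+1})-\Phi(\gamma l_j)\big).$$

The *charge* of an atom is the sum of $c(J)$ over the non-root intervals it visits. All but the last of these contain at least two atoms. By (3), the expected mass-weighted charge is at most
$$2\log|V|+8\sum_{j<h}\big(\Phi(2l_{j+1})-\Phi(\gamma l_j)\big).$$
The ranges $[\gamma l_j,2l_{j+1}]$ lie in $(0,4]$. Each number belongs to at most $c_0=2+\log_b(2/\gamma)=O(1/\varepsilon)$ of them. So the sum is at most $c_0\Phi(4)$, and the whole expression is at most $(2+40c_0)\log|V|$.

Discard atoms whose charge exceeds four times this bound. By Markov's inequality, this removes expected mass at most $1/4$. Thus mass at least $1/2$ survives for some $\xi$. The intervals visited by the surviving atoms form the required tree, with $Q_0=\Gamma^{2h}|V|^{8+160c_0}$. By (2), $Q_0=N^{O(1/\varepsilon)}$. ∎

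## 4. Proof of Proposition 4

Set
$$m=\big\lceil\sqrt{sh/b}\,\big\rceil,\qquad \eta=\frac1{bm},\qquad \delta=\frac1{(b+1)h}.$$

### 4.1 The algorithm

A *plan* from a state consists of a schedule, an end state and a *score*; the schedule lies between the two states. Plans from Direct have score equal to their reward. Direct uses the final time of the instance as its bound $T$.

The *score classes* are $\{0\}$ and the intervals $[(1+\delta)^i,(1+\delta)^{i+1})$. To *prune* a table of plans, keep one earliest-ending plan for each end vertex and score class.

Both procedures below take a start state $P$, an end vertex $y$, a set $R$ of available requests, a threshold $\theta$ and a budget $Q\ge1$.

**$\mathrm{Chain}_j(P,y,R,\theta,Q)$.** For each list $c_1,c_2,\dots$ of Lemma 6 for the pair $x(P),y$, initialize a table with the empty plans of score 0 that travel from $P$ directly to each vertex. Then repeat the following round $b$ times.

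1. For all positions $u,w$ with $uw\le Q$, and each plan $(A,(c_u,t),g)$ in the table at the start of the round, call
$$\mathrm{Solve}_{j-1}\big((c_u,t),\,c_w,\,R\setminus A,\,\theta,\,Q/(uw)\big).$$
2. Append each returned plan to $A$. If the returned score is $g'$, give the result the score
$$g+g'+\eta\,\pi(\{v\in A:d_v\ge t\}). \tag{4}$$
The last term is the *bonus*.
3. Extend each result by a shortest path to every vertex, add these plans to the table, and prune.

Return the plans that end at $y$, from all the tables.

**$\mathrm{Solve}_j(P,y,R,\theta,Q)$.** Return the plans of $\mathrm{Direct}(P,y,\{v\in R:d_v<\theta\})$. If $j>0$, also return the following.

* If $m\nmid j$, return the plans of $\mathrm{Chain}_j(P,y,R,\theta,Q)$.
* If $m\mid j$, choose new thresholds. Let $\theta_1<\dots<\theta_p$ be the numbers $d_v+1$, and let $\theta_0=-\infty$. *Run $i$* means $\mathrm{Chain}_j(P,y,R,\theta_i,Q)$. For each power $g$ of $1+\delta$ in $[1,2n^2]$:
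  * Call $i$ *early* if run $i$ has a plan of score at least $g$ ending by time $\theta_i$. Index $0$ is not early. Declare $p+1$ early.
  * By bisection, find a non-early $i$ such that $i+1$ is early.
  * Return the plans of run $i$ and, if $i<p$, of run $i+1$. Any of these plans that ends before the threshold of its run is first extended by waiting until that threshold.

### 4.2 Scores and running time

**Lemma 8.** A plan with schedule $A$ has score between $\pi(A)$ and $2\pi(A)$.

*Proof.* A request $v$ enters a plan through Direct, in some call $\mathrm{Solve}_j$ with threshold $\theta>d_v$. Let $j'$ be the least multiple of $m$ greater than $j$. On levels $j+1,\dots,\min\{j',h\}$, the request contributes to at most $bm$ bonuses, each time by $\eta\pi_v$.

If $j'\le h$, then $\theta$ was chosen by the enclosing call $\mathrm{Solve}_{j'}$. The plan leaves that call with end time at least $\theta>d_v$. End times never decrease, so $v$ earns no further bonus. ∎

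Positive scores therefore lie in $[1,2n^2]$, and there are $\log^{O(1)}N$ score classes. For each pair $(u,w)$, a call to Solve thus makes at most $F=\log^{O(1)}N$ calls to Solve on the next level.

We claim that a level-$j$ call with budget $Q$ generates at most $(4F)^jQ^2$ calls in total. This is clear for $j=0$, and the induction step is
$$1+F\sum_{u,w\ge1}(4F)^{j-1}\frac{Q^2}{u^2w^2}\le1+3F(4F)^{j-1}Q^2\le(4F)^jQ^2.$$
The other work is polynomial per call. By (2), a call at level $h$ with budget $Q_0$ takes time $N^{O(1/\varepsilon)}$.

### 4.3 The approximation ratio

Fix a fan and its tree from Lemma 7. The *span* of a node $J$ is $[t(a_J),t(z_J)]$. An internal node is *marked* if $m$ divides its level. Let $T_J$ be the end of the span of the nearest marked proper ancestor of $J$, or $\infty$ if there is none.

Consider a request $v$ held by a leaf. Its *home* is the highest marked ancestor of that leaf whose span lies in $[r_v,d_v]$. If there is none, its home is the leaf. Call $v$ *forward* if its home $J$ satisfies $d_v<T_J$.

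If $v$ is not forward, its home has a nearest marked proper ancestor $J'$. The span of $J'$ is not in the window of $v$, so $r_v>t(a_{J'})$. Thus $v$ becomes forward when time is reversed. Reversal preserves schedules, flatness, the lists, the tree and the homes.

We run the algorithm on both the instance and its reversal. So we may assume that forward requests carry at least a quarter of the fan's value.

Let $O_J$ be the set of forward requests whose home is $J$ or a descendant of $J$. Put
$$\beta_j=bm+3s(1+\lfloor j/m\rfloor),\qquad \zeta_j=(1+\delta)^{-(b+1)j}.$$
Call $\theta$ *valid for $J$* if $d_v<T_J$ implies $d_v<\theta$ for every request $v$.

**Lemma 9.** Let $J$ have level $j$. Suppose that:

* $P$ is at the vertex of $a_J$ and $t(P)\le t(a_J)$;
* $\theta$ is valid for $J$;
* $Q$ is at least the product of the positions along every path below $J$.

Then for every $R$, the call $\mathrm{Solve}_j(P,x(z_J),R,\theta,Q)$ returns a plan that ends by $t(z_J)$ and has score at least $\zeta_j\,\pi(O_J\cap R)/\beta_j$.

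*Proof.* We induct on $j$. Call a plan *timely* if it ends by $t^*=t(z_J)$. Write $\pi(O_J\cap R)=X+Y$, where $X$ counts the requests whose home is $J$.

*Requests with home $J$.* For each $i\le s$, concatenate the $i$-th schedules of the steps held below $J$, and keep only the requests counted in $X$. The result lies between $a_J$ and $z_J$. It is flat: either $J$ is a leaf and it is part of a flat schedule, or all its windows contain the span of $J$.

These requests are forward, so they satisfy $d_v<\theta$. One of the $s$ schedules has reward at least $X/s$. Hence Direct returns a timely plan of score at least $X/(3s)$. This proves the lemma for leaves, where $Y=0$.

*Requests with lower homes.* Let $J$ have children $J_1,\dots,J_k$. Run Chain with any threshold valid for the children, and consider the list assigned to $J$. Put $a_{J_{k+1}}=z_J$.

We claim that after $i\le k$ rounds, the table has a plan that ends at the vertex of $a_{J_{i+1}}$, no later than $t(a_{J_{i+1}})$, with score at least
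$$(1+\delta)^{-i}\,\frac{\zeta_{j-1}}{\beta_{j-1}}\sum_{i'\le i}\pi(O_{J_{i'}}\cap R).$$
For $i=0$ this holds because $P\preceq a_{J_1}$.

For the step, take the plan given after round $i-1$, with schedule $A$ and end time $t\le t(a_{J_i})$. Round $i$ calls Solve on it with the positions $u_{J_i},w_{J_i}$, and this call meets the hypotheses of the lemma for $J_i$. Every request of $O_{J_i}$ has deadline at least $t(a_{J_i})\ge t$. So the call returns a plan ending by $t(z_{J_i})$ with score at least
$$\frac{\zeta_{j-1}}{\beta_{j-1}}\Big(\pi(O_{J_i}\cap R)-\pi(\{v\in A:d_v\ge t\})\Big).$$
Since $\zeta_{j-1}/\beta_{j-1}\le\eta$, the bonus in (4) covers the subtracted term. The extension to the next vertex arrives in time because $z_{J_i}\preceq a_{J_{i+1}}$. Pruning loses at most a factor $1+\delta$. This proves the claim.

Each remaining round also loses at most a factor $1+\delta$. So Chain returns a timely plan of score at least
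$$g^*=(1+\delta)^{-b}\,\zeta_{j-1}Y/\beta_{j-1}.$$
If $J$ is unmarked, then $X=0$ and $\theta$ is valid for its children, and we are done.

*Marked nodes.* We may assume $Y>0$. Let $g$ be the largest power of $1+\delta$ not exceeding $\max\{1,g^*\}$. Let $i^*$ be the largest index with $\theta_{i^*}\le t^*$.

Every threshold of index at least $i^*$ is valid for the children. Since positive scores are at least 1, each such run has a timely plan of score at least $g$. Let $i$ be the index found by the bisection for $g$.

* If $i\ge i^*$, take that plan from run $i$. As $i$ is not early, the plan ends after $\theta_i$, so no waiting is added.
* If $i<i^*$, then run $i+1$ is early. After waiting, it supplies a plan of score at least $g$ that ends at $\theta_{i+1}\le t^*$.

In both cases Solve returns a timely plan of score at least $g\ge\zeta_jY/\beta_{j-1}$. Finally,
$$\max\Big\{\frac X{3s},\frac Y{\beta_{j-1}}\Big\}\ge\frac{X+Y}{3s+\beta_{j-1}}=\frac{X+Y}{\beta_j}.\qquad∎$$

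Call Solve at level $h$ with all requests, $\theta=\infty$ and $Q=Q_0$. Output the best schedule that ends in time. Since $\zeta_h\ge1/e$, Lemmas 8 and 9 show that its reward is at least the fan's value divided by $8e\beta_h$. Moreover,
$$\beta_h\le bm+3s+3sh/m=O\big(s+b+\sqrt{sbh}\big)=O\big(s+\sqrt s\,\log^{1/2+\varepsilon}\kappa\big).$$
This proves Proposition 4. ∎

## 5. Fans with many steps

**Proposition 10.** Let $s$, $T$ and $L\ge S\ge1$ be given. Let $W$ be the longest window length, and put
$$\kappa=4+\min\{n,\lceil W/L\rceil,\lceil D/L\rceil\}.$$
In polynomial time one can find a schedule, with free endpoints, whose reward is $\Omega(1/\beta(s,\kappa))$ times the value of any width-$s$ fan within $[0,T]$ whose steps each last at least $L$.

*Proof.* Round the rewards as in Section 2 and fix a vertex $x$. There are three cases, according to the term that attains the minimum.

*The term $n$.* Apply Proposition 4 between $(x,-D)$ and $(x,T+D)$.

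*The term $W/L$.* Cut the fan into blocks of $\kappa$ consecutive steps, the last possibly shorter. Keep the odd blocks or the even blocks, whichever have more value. More than $W$ time separates two kept blocks. So every request in a kept block is released after the previous kept block ends.

Maintain a table with an earliest-ending schedule for each end vertex and each total reward. Start from the empty schedules at time 0. In each of $n$ rounds, extend every entry by Proposition 4, applied to its unused requests. Try every end vertex and every reward target up to $n^2$, and find the end time by bisection.

By induction, after $i$ rounds some entry ends at a state $\preceq$ the last state of the $i$-th nonempty kept block, with at least $1/\beta$ of the value of the first $i$ such blocks. Indeed, the previous entry ended before any request of the new block was released, so all those requests are available.

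*The term $D/L$.* Cut time into slots of length $D+S$. Schedules whose services start in different slots of the same parity can always be concatenated.

For each parity, process its slots in order. In each slot, clip the windows of the unused requests so that service must start in that slot, and apply Proposition 4 between $(x,-D)$ and $(x,T+D)$. Skip slots in which no unused request can start, and serve at least one request in every other slot. At most $n$ slots are then processed.

The fan's services that start in one slot come from at most $(D+S)/L+2\le\kappa$ steps. They form a fan for the clipped windows. Each request of the fan in this parity is either served by us or was available in its slot. So their value is at most $\beta+1$ times our reward. Take the better parity. ∎

## 6. Proof of Theorem 1

Let $L$ be the shortest predicted window length. By (1), $L_{\min}\le L\le2L_{\min}$. Put $\sigma=4\Lambda+1\le L$.

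The *planning instance* consists of the predicted requests, with service time $S=\lambda$ and with each window widened by $2L$ on both sides. Let $T$ be the last predicted deadline plus $3L$.

**Lemma 11.** The planning instance has a fan within $[0,T]$ of width $2\sigma$ and value at least $\mathrm{OPT}/\rho$, whose steps each last at least $L$.

*Proof.* Let the true optimum start its services at states $(x_1,t_1),\dots,(x_p,t_p)$. Append fewer than $\sigma$ dummy unit services at the last vertex so that $\sigma\mid p$. Put $(x_{p+1},t_{p+1})=(x_p,t_p+L)$. For $i\le j$,
$$\ell(x_i,x_j)\le t_j-t_i-(j-i). \tag{5}$$

Split the services into batches of $\sigma$ consecutive ones. Consider a real service $j$ in the batch $f,\dots,f+\sigma-1$. Schedule its matched prediction at time
$$t'_j=t_j-(j-f)+\Lambda.$$
By (5), this start is reachable from $(x_f,t_f)$. After the service, the server can reach $x_{f+\sigma}$ by time
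$$t'_j+\lambda+\Lambda+\ell(x_j,x_{f+\sigma})\le t_{f+\sigma}.$$
The service interval lies in $[t_j-L,t_j+L]$, which lies in the widened window because $\tau\le L/2$.

Group the batches greedily into steps. A step that starts at time $t$ takes all remaining batches that start before $t+L$. Each step then lasts at least $L$.

All batches of a step but the last lie in $[t,t+L]$, and their widened windows contain this interval. For each $i\le\sigma$, their $i$-th predictions therefore form a flat schedule. The last batch gives at most $\sigma$ singleton schedules. The fan contains the prediction of every request served by the optimum. ∎

The widened windows have length at most $L_{\max}+4L$. So Proposition 10 finds a schedule $A$ whose predicted reward satisfies
$$\pi(A)\ge\frac{\mathrm{OPT}}{\rho\cdot O(\lambda+\sqrt\lambda\,\log^{1/2+\varepsilon}\kappa)}, \tag{6}$$
with $\kappa$ as in Theorem 1.

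Shift $A$ by a uniformly random integer in $[-4L,4L]$, drop stops at negative times, and follow the result. At each stop, consider the released, unserved true requests within distance $\Lambda$ that can still be served on time. Serve one of greatest reward and return. This takes at most $2\Lambda+1=S$ time.

Fix a stop with unshifted time $t$, and let $[r,d]$ be the window of its matched true request. Call the stop *good* if its shifted time lies in $[r,d-\Lambda-1]$. This interval contains at least $3L_{\min}/4\ge3L/8$ integers, and $t$ is within $5L/2$ of it. So at least $3L/8$ of the $8L+1$ shifts make the stop good, and it is good with probability at least $1/24$.

At a good stop, either the matched request has already been served, or the stop earns at least that request's reward. The requests matched to good stops thus have total reward at most twice the reward earned. The expected reward is therefore at least $\pi(A)/(48\rho)$. With (6), this proves Theorem 1. ∎

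## 7. Lower bounds

Apart from the model parameters, notation in this section is independent of the earlier sections.

### 7.1 Proof of Theorem 2(a)

Let $\sigma=4\Lambda+1$. Join $\sigma\rho^2$ sites to a central vertex by edges of length $\sigma+1$. Predict $\sigma$ requests at each site, with window $[1,\sigma+1]$ and reward $\rho$.

At one uniformly random site, the true requests are at the site itself and have reward $\rho^2$. At every other site they have reward 1 and lie on separate leaves at distance $\Lambda$. The optimum is $\sigma\rho^2$.

The algorithm can serve only near the site where it starts. It starts at the special site with probability at most $1/(\sigma\rho^2)$, and elsewhere it serves at most two requests. Its expected reward is at most 3. ∎

Suppose instead that one time unit could serve all requests at a vertex. For $\Lambda\ge1$, the same example with $k$ sites and $k$ requests per site would give ratio $\Omega(k)$ with $\Lambda,\rho,D,L_{\max}$ fixed. This justifies the convention in Section 1.

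### 7.2 A coverage gadget

We use the following form of the PCP and parallel repetition theorems [8, 13]. Given a 3-CNF formula of size $\nu$ and $\delta\in(0,1/2)$, one can construct in time $\nu^{O(\log(1/\delta))}$ a biregular bipartite graph $(U,W)$ with a map $f_{uw}:\mathbb Z_q\to\Sigma$ on each edge, where $q\ge2$. Labels $a_u\in\mathbb Z_q$ and $b_w\in\Sigma$ satisfy the edge $uw$ if $f_{uw}(a_u)=b_w$.

* If the formula is satisfiable (YES), some labeling $(a^*,b^*)$ satisfies all edges.
* Otherwise (NO), every labeling satisfies at most a $\delta$ fraction of the edges.

Let $X=U\times\mathbb Z_q$. Choose a uniform $w\in W$, independent uniform neighbors $u_1,u_2$ of $w$, and a uniform function $\vartheta:\Sigma\to\{1,2\}$. Define the random set
$$Y=\{(u_i,a):\ i\in\{1,2\},\ \vartheta(f_{u_iw}(a))=i\}\subseteq X.$$
Each element of $X$ lies in $Y$ with probability $1/|U|$. In the YES case, $Y$ always contains a pair $(u,a^*_u)$.

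Let $\psi(t)=1-(1-\min\{t,2\}/2)^2$. This function is concave and nondecreasing. In the NO case, every $A\subseteq X$ satisfies
$$\Pr[Y\cap A\ne\emptyset]\le\psi(|A|/|U|)+\delta. \tag{7}$$

To prove (7), let $n_u=\min\{2,|\{a:(u,a)\in A\}|\}$. Given $w,u_1,u_2$, the probability is at most $1-(1-n_{u_1}/2)(1-n_{u_2}/2)$, except when $n_{u_1}=n_{u_2}=1$ and the two labels have the same projection.

The exception has probability at most $\delta$. Otherwise, give each $u$ with $n_u=1$ its unique label, and give each $w$ the most common projection of these labels; this satisfies more than a $\delta$ fraction of the edges.

Given $w$, the vertices $u_1,u_2$ are independent, so the bound averages to $\psi(\mathbb E[n_{u_1}\mid w])$. Jensen's inequality now gives (7).

### 7.3 Amplification

Fix an integer $H\ge2$ and put
$$m=\lambda H,\qquad \delta=(m+8)^{-2},\qquad K=m^2,\qquad B=K|X|.$$

*Phases* are the nodes of a complete $B$-ary tree of depth $m$. The children of a phase are indexed by $X\times[K]$, and the leaves are called *bottom phases*. *Districts* are the strings $c\in\mathbb Z_q^m$.

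Create $B^{3m}$ independent *jobs* in each district. A job in district $c$ has a random set of *active* phases. The root is active. Each active phase of depth $j-1$ independently draws $Y$ and a uniform $i\in[K]$, and activates the children $(u,a+c_j,i)$ for $(u,a)\in Y$.

A given child is thus activated with probability $q/B$. The expected number of jobs of one district active at one bottom phase is $\mu=B^{2m}q^m$. The total number of jobs is $\mathcal J=\mu B^m$.

A *coloring* assigns an element of $\mathbb Z_q$ to each non-root phase. It *hits* a job in district $c$ if the job is active at a bottom phase whose path from the root has colors $c_1,\dots,c_m$.

**Lemma 12.** With probability at least $0.9$:

1. For each district and bottom phase, between $1$ and $2\mu$ jobs are active.
2. In the YES case, some coloring hits every job. In it, the color of a child $(x,i)$ depends only on $x$.
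3. In the NO case, every coloring hits at most $9\mathcal J/m$ jobs.

*Proof.* There are at most $\mu$ pairs in part 1, so by Chernoff bounds it fails with probability at most $2\mu e^{-\mu/3}$. For part 2, color the child $(u,a,i)$ with $a-a^*_u$. Every active non-bottom phase then has an active child of the required color.

For part 3, fix a coloring. For a phase $\phi$ of height $j$ and a suffix $c\in\mathbb Z_q^j$, consider a job with that district suffix which is active at $\phi$. Let $p(\phi,c)$ be the probability that it has an active path below $\phi$ with colors $c$. Let $\bar p(\phi)$ be the average over $c$.

Write $c=(c_0,c')$. Sample the choices below all children of $\phi$ first, and then $i$ and $Y$. By (7) and concavity,
$$p(\phi,c)\le\psi\Big(\frac qB\sum_{\phi'\text{ child of color }c_0}p(\phi',c')\Big)+\delta .$$
Averaging over $c$ and using concavity again,
$$\bar p(\phi)\le\psi\Big(\frac1B\sum_{\phi'\text{ child}}\bar p(\phi')\Big)+\delta .$$
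For $8\le t\le m+8$, we have $\psi(8/t)+\delta=8/t-16/t^2+\delta\le8/(t+1)$. By induction, $\bar p(\phi)\le8/(j+8)$.

The expected number of hit jobs is therefore at most $8\mathcal J/m$. By Hoeffding's inequality, the number exceeds $9\mathcal J/m$ with probability at most $\exp(-2\mu B^m/m^2)$. There are at most $q^{2B^m}$ colorings, and $\mu/m^2\ge B^3$. A union bound finishes the proof. ∎

### 7.4 The routing instances

Fix jobs as in Lemma 12. We build instances $I_0,\dots,I_H$ on trees. Instance $I_k$ has a base vertex and time horizon $[0,T_k]$. Instance $I_0$ is a single vertex without requests, with $T_0=\lambda$. To build $I_k$, write $T=T_{k-1}$.

**Time.** A *cell* has length $2T$. A bottom phase consists of $4\mu H$ cells. Let $\theta_j$ be the length of a phase of depth $j$. A phase of depth $j-1$ consists, for each $x\in X$ in turn, of a gap of length $\theta_j$ followed by the children $(x,1),\dots,(x,K)$. The horizon is the root phase followed by a gap of length $\theta_1$.

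There are $C=4H\mathcal J$ cells, and
$$T_k\le(1+1/K)^{m+1}\,2TC\le(1+3/m)\,2TC. \tag{8}$$

**Space.** The districts are the leaves of a complete $q$-ary tree. Choose its edge lengths so that districts first differing in coordinate $j$ are at distance $\theta_j$. This is possible because the $\theta_j$ are even and decreasing. Any one district is the base vertex. Each job has its own copy of the tree of $I_{k-1}$, whose base is joined to the job's district by an edge of length $2T$.

**Requests.** There are two kinds.

* Each job has $HT$ *long requests* at its base, with window $[0,T_k]$ and reward $4/(CT)$. All long requests together have reward 1.
* For each cell of each bottom phase at which it is active, a job has a *box*. This is a copy of the requests of $I_{k-1}$, placed in the job's tree and in the first half of the cell, with rewards divided by $C$.

Call a unit-service schedule *slow* if its start times are at least $\lambda$ apart.

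**Lemma 13.** Every schedule of $I_H$ earns at most $H$. In the YES case some schedule earns at least $H/2$. In the NO case every slow schedule earns at most $45/\lambda$.

*Proof.* The trees of different jobs are at least $4T$ apart. So all services starting in one cell belong to one job, and at most one box is used per cell. By induction, a schedule of $I_k$ earns at most $k$.

*YES case.* Let $y_k$ be the best reward of a walk in $I_k$ that starts and ends at the base. Take the coloring of Lemma 12(2). A gap of length $\theta_j$ suffices to change coordinate $j$ of the current district. So the walk can spend each bottom phase in the district given by the colors on its root path. The last gap returns it to the base.

In each bottom phase, visit all active jobs of that district. Travel takes at most $4\mu$ cells. At least $4\mu(H-1)\ge2\mu H$ cells remain. Divide all of them among these jobs, giving each at least $H$.

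In each such cell, collect $y_{k-1}/C$ from the box, and then serve up to $T$ long requests. Every job is hit, so all long requests are served. Hence $y_k\ge1+(1-1/H)y_{k-1}$, which gives $y_H\ge H(1-1/e)\ge H/2$.

*NO case.* Let $s_k$ be the best reward of a slow schedule of $I_k$, and fix such a schedule. All services starting in one phase of depth $j$ lie in districts that agree in their first $j$ coordinates. Color the phase with the common $j$-th coordinate, or arbitrarily if no service starts in it. Split the reward into three parts.

* Long requests of hit jobs contribute at most $9/m$.
* Services starting in gaps contribute at most $(3/m)\cdot2TC\cdot4/(CT)=24/m$, by (8).
* The rest is bounded cell by cell. If the cell's job is active at the current bottom phase, then it is hit. Only its box remains to be counted, and this gives at most $s_{k-1}/C$. Otherwise the job has no box in this cell. At most $\lceil2T/\lambda\rceil\le3T/\lambda$ long requests are served, giving at most $12/(\lambda C)$.

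Thus $s_k\le33/m+\max\{s_{k-1},12/\lambda\}$. It follows that $s_H\le33H/m+12/\lambda=45/\lambda$. ∎

### 7.5 Proof of Theorem 2(b)

The predicted instance consists of $\lambda H$ copies of $I_H$, joined to a new vertex by edges of length $T_H+1$, with all times increased by 1. In one uniformly random copy, the true requests equal the predicted ones. In the other copies, each request moves to its own leaf at distance $\Lambda$. These leaves are present in every copy, and nothing moves if $\Lambda=0$. We have $\tau=0$, $\rho=1$ and $L_{\min}=T_1\ge8\lambda$, so (1) holds.

An online algorithm can serve only in the copy where it starts, and this choice is independent of the special copy. In any other copy, its services form a slow schedule of $I_H$. By Lemma 13, its expected reward in the NO case is at most
$$\frac{45}\lambda+\frac H{\lambda H}=\frac{46}\lambda .$$
In the YES case, an algorithm of ratio at most $\lambda H/200$ earns at least $100/\lambda$ in expectation. Rewards lie in $[0,H]$, so $\mathrm{poly}(\lambda H)$ simulations distinguish the two cases with bounded error.

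Each of the $H$ layers multiplies the size and the horizon by $B^{O(m)}$. The rewards have common denominator $C^HT_H$ and can be scaled to integers. So the construction time, the size and all numbers in the instance are at most
$$\exp\big(O(\lambda H^2\log(\lambda H)\log\nu)\big). \tag{9}$$

We may assume $\varepsilon<1-a$. Choose
$$z=\lceil\log\nu\rceil^{\lceil2/\varepsilon\rceil},\qquad Z=2^z,\qquad \Lambda=\lfloor z^a\rfloor-1,\qquad H=\lceil z^{(1-a-\varepsilon)/2}\rceil .$$
Then $\lambda H^2=\Theta(z^{1-\varepsilon})$. For large $\nu$, the quantity (9) is at most $Z$, which is quasi-polynomial in $\nu$. Also
$$\lambda H/200=\Theta\big(\sqrt\lambda\,z^{1/2-\varepsilon/2}\big),$$
which exceeds $\sqrt\lambda\,\log^{1/2-\varepsilon}Z$ for large $\nu$. An algorithm with the latter ratio would therefore decide satisfiability in randomized quasi-polynomial time. ∎

### 7.6 Proof of Corollary 3

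Every schedule is a fan of width 1 with one request per step. So Proposition 4 with $S=0$, $s=1$ and $\kappa=n+4$ gives the upper bound. For unit rewards, trying every $\kappa$ gives the bound in terms of $\mathrm{OPT}$.

For the lower bound take $a=0$ above. Then $\lambda=1$, every schedule is slow, and Lemma 13 is an offline gap of $H/90$.

To remove service times, use the reduction of [3]. Double all lengths, move each request to a new leaf at distance 1, and replace its window by $[2r_v+1,2d_v-1]$. A service starting at $t$ becomes a visit at time $2t+1$. Conversely, a visit at time $t'$ becomes a service starting at $\lfloor(t'-1)/2\rfloor$. Both maps preserve feasibility, and the network remains a tree. ∎
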